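\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{corollaryc}{Corollary C}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\CA}{$C^*$-algebra}
\newcommand{\CAs}{$C^*$-algebras}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\QT}{\mathrm{QT}}
\newcommand{\TQT}{\widetilde{\mathrm{QT}}}
\newcommand{\Ped}{\mathrm{Ped}}
\newcommand{\Her}{\mathrm{Her}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\LAff}{\mathrm{LAff}}
\newcommand{\RR}{\mathrm{RR}}
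\newcommand{\sr}{\mathrm{sr}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dt}{\delta}
\newcommand{\wtd}{\widetilde}
\newcommand{\ol}{\overline}

\title{From Finite Real Rank to Real Rank Zero:\\
{\large General Position and Tracial Approximate Oscillation Zero}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fu proved that a separable simple \CA\ $A$ of stable rank one has tracial approximate oscillation zero, and that $l^\infty(A)/J_A$ has real rank zero, where $J_A$ is the trace-kernel ideal for 2-quasitraces. We show that stable rank one can be weakened to finite real rank. For every \CA\ $A$ of finite real rank, not necessarily simple or separable, the real rank and the stable rank of $l^\infty(A)/J_A$ are the suprema of the corresponding ranks of the subhomogeneous quotients of $A$.

For a unital \CA\ without finite-dimensional representations, we show that the uniform tracial completion either has real rank zero and stable rank one, or has both ranks infinite. We give applications to ranks of operators, strict comparison and uniform property $\Gamma$.
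\end{abstract}

\section{Introduction}

The stable rank $\sr(A)$ (\cite{Rff}) and the real rank $\RR(A)$ (\cite{BP}) are two versions of covering dimension for a \CA\ $A$. They satisfy $\RR(A)\le 2\,\sr(A)-1$, and every value of the stable rank occurs for simple \CAs\ (\cite{V99}). One may ask how much of this dimension survives in the tracial sequence algebra $l^\infty(A)/J_A$. Fu and Lin introduced tracial approximate oscillation zero and showed that it forces this algebra to have real rank zero (\cite[Theorem 6.4]{FL}). Fu then proved that every separable simple \CA\ of stable rank one has both properties (\cite[Theorem A]{Fu}). His proof combines techniques of Lin (\cite{Lin}) with the infima in the Cuntz semigroup found by Antoine, Perera, Robert and Thiel (\cite{APRT}), whose construction needs stable rank one.

Real rank zero at the tracial level has since become a criterion for uniform property $\Gamma$. For separable simple unital non-elementary \CAs\ with traces, Vaccaro showed that real rank zero of the uniform tracial ultrapower gives uniform property $\Gamma$ under tracially locally finite nuclear dimension (\cite{Vac}). A preprint of OpenAI obtains this under nuclearity (\cite{OA1}). Besides stable rank one, there are two other known routes to real rank zero. The first is approximation by subhomogeneous algebras with controlled dimension growth (\cite{EN,Vac}), which Kessinger and Toms extended to subquadratic growth (\cite{KT}). The second is a regularity assumption. Evington and Tikuisis proved that factorial tracially complete \CAs\ with complemented partitions of unity have real rank zero and stable rank one (\cite{ET}), and \cite{EHSSTW} treats tracial ultrapowers under comparison and divisibility assumptions. Some hypothesis is needed, because Toms constructed a simple AH algebra without uniform property $\Gamma$ (\cite{Toms26}).

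A related question, due to N.~P.~Brown, asks whether the canonical map $\Gamma:\Cu(A)\to\LAff_+(\TQT(A))$ is surjective for simple non-elementary $A$. The answer is yes for separable algebras of stable rank one (\cite{T20,APRT}). Thiel recently gave an approximate solution over traces, and deduced that unital simple non-elementary \CAs\ with strict comparison by traces are pure (\cite{T26}). His argument uses additivity of traces, and 2-quasitraces need not be additive (\cite{OA2}). The exact problem is listed as open in \cite{EHSSTW}.

Our main theorem replaces stable rank one by finite real rank and computes both ranks of the tracial sequence algebra. Let $I_n(A)$ be the intersection of the kernels of the irreducible representations of $A$ of dimension at most $n$.

\begin{theorema}
{\rm (Theorems \ref{formula} and \ref{osc})}
Let $A$ be a \CA\ with $\QT(A)\ne\emptyset$. Suppose that $A$ or $l^\infty(A)/J_A$ has finite real rank. Then
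\begin{align*}
\RR(l^\infty(A)/J_A)&=\sup_n\RR(A/I_n(A)),\\
\sr(l^\infty(A)/J_A)&=\sup_n\sr(A/I_n(A)).
\end{align*}
In particular, if $A$ is simple or has no nonzero finite-dimensional representation, then $l^\infty(A)/J_A$ has real rank zero and stable rank one. If $A$ is algebraically simple, then $A$ has tracial approximate oscillation zero.
\end{theorema}

This contains Fu's theorem (Remark \ref{recover}). In the simple case the hypothesis is necessary as well as sufficient. The method also applies to the uniform tracial completion $\ol A^X$ with respect to any compact set $X$ of quasitraces.

\begin{theoremb}
{\rm (Theorem \ref{dich})}
Let $A$ be a unital \CA\ with no nonzero finite-dimensional representation, and let $X\subset\QT(A)$ be compact and nonempty. Then either $\ol A^X$ and $l^\infty(A)/J_X$ both have real rank zero and stable rank one, or they both have infinite real rank and infinite stable rank. The first case occurs whenever $\RR(A)<\infty$.
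\end{theoremb}

The second case also occurs (Remark \ref{toms}). We draw the following consequences.

\begin{corollaryc}
{\rm (Theorems \ref{ranks}, \ref{strict} and \ref{gamma})}
Let $A$ be a simple non-elementary \CA\ with a nonzero densely defined 2-quasitrace.

{\rm (1)} Suppose that $A$ is unital and has finite real rank, finite stable rank or finite radius of comparison. Then the canonical map $\Gamma$ is surjective. If $A$ is also separable and nuclear, then $A$ has uniform property $\Gamma$.

{\rm (2)} Suppose that $A$ is separable and has strict comparison with respect to 2-quasitraces. Then $A$ is pure and has stable rank one.
\end{corollaryc}

The assertion about uniform property $\Gamma$ relies on \cite{OA1}. Theorems A and B do not.

The proofs rest on a general position theorem (Theorem \ref{generic}). If $A$ is separable and unital with $\RR(A)\le r$, then a generic element has normalized nullity at most $3\sqrt{(r+1)/n}$ in every irreducible representation of dimension $n$, and nullity zero at every extreme quasitrace of type II$_1$. The idea is that a $k\times k$ block of an $N\times N$ matrix has enough entries to fill $r+1$ columns of height $N$ once $k^2\ge(r+1)N$. The real rank condition then keeps the block from vanishing. This is an abstract form of the codimension count of Kessinger and Toms (\cite{KT}; see also \cite[Example 3.5]{EN}), with no subhomogeneous model assumed. The use of Baire category recalls Lindenstrauss's treatment of the small boundary property (\cite{Lind}).

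Section 2 collects the facts about quasitraces that we use. Section 3 shows that density of elements of nullity zero bounds the ranks of the tracial algebras. Section 4 proves the general position theorem, and Section 5 deduces Theorems A and B. The applications are in Section 6. An appendix contains two routine arguments.

\section{Preliminaries}

\begin{nota}\label{basic}
For a \CA\ $A$, we write $A_+^1$ for the positive contractions, $\Her(a)$ for $\ol{aAa}$, and $\Ped(A)$ for the Pedersen ideal. The algebra $\wtd A$ is obtained by adjoining a new unit, even when $A$ is unital. The compact operators are denoted by $\K$. For $\ep>0$, the function $f_\ep$ is $0$ on $(-\infty,\ep]$, $1$ on $[2\ep,\infty)$, and linear in between.

Cuntz subequivalence and equivalence are written $\lesssim$ and $\sim$. If $a\le b$ are self-adjoint, then $a_+^3\le a_+b_+a_+$, so $a_+\lesssim b_+$. We use R{\o}rdam's lemma (\cite[Proposition 2.4]{Ror}) in the following form. If $a\lesssim b$ and $g\ge0$ is continuous and vanishes near $0$, then $g(a)=x^*x$ for some $x$ with $xx^*\in\Her(b)$.
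\end{nota}

\begin{df}
Let $A$ be unital. A \emph{tuple space} $E(A)$ is either $A^s$ or $(A_{sa})^s$ for some $s\in\N$, with the norm $\max_i\|x_i\|$. For another unital algebra $D$, we write $E(D)$ for the space of the same kind and length. We regard $x\in E(A)$ as a column and put $|x|=(\sum_ix_i^*x_i)^{1/2}$. We call $x$ \emph{unimodular} if $|x|$ is invertible.

Then $\sr(A)\le s$ means that the unimodular tuples are dense in $A^s$, and $\RR(A)\le s-1$ means that they are dense in $(A_{sa})^s$. For an arbitrary \CA\ $A$, the ranks are those of $\wtd A$.
\end{df}

Neither rank increases on passing to a closed ideal or a quotient (\cite[Theorems 4.3 and 4.4]{Rff}, \cite[Th\'eor\`eme 1.4]{EH}). Real rank zero passes to matrix algebras and hereditary subalgebras (\cite{BP}).

By convention, $I_n(A)=A$ if $A$ has no irreducible representation of dimension at most $n$. By the Amitsur--Levitzki theorem, $I_n(A)$ is the closed ideal generated by the values of the standard polynomial of degree $2n$. Thus every $*$-homomorphism $A\to D$ maps $I_n(A)$ into $I_n(D)$. Also $I_n(\wtd A)=I_n(A)$.

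\begin{df}
Quasitrace always means 2-quasitrace in the sense of \cite{BH}, and $\QT(A)$ is the set of bounded quasitraces of norm one. Quasitraces are order preserving and norm continuous. They extend canonically to matrix algebras, and we do not normalize the extensions. The restrictions to $A$ of the elements of $\QT(\wtd A)$ are exactly the quasitraces of norm at most one. If $A$ is unital, then $\QT(A)$ is compact and convex, and it is metrizable when $A$ is separable. See \cite{BH} for these facts.

Let $A$ be unital and $\tau\in\QT(A)$. Put $d_\tau(a)=\sup_\ep\tau(f_\ep(a))$ for positive $a$, and $\rk_\tau(x)=d_\tau(x^*x)$ for a rectangular matrix $x$ over $A$. The \emph{nullity} of $x\in E(A)$ is
\[
\nu_\tau(x)=1-\rk_\tau(x).
\]
For a nonempty compact set $X\subset\QT(A)$, put $\nu_X(x)=\sup_{\tau\in X}\nu_\tau(x)$.
\end{df}

\begin{prop}\label{rk}
Let $A$ be unital, $\tau\in\QT(A)$, and $X\subset\QT(A)$ compact and nonempty.

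{\rm (i)} The function $\rk_\tau$ is invariant under adjoints, subadditive, and additive on block diagonal matrices and on orthogonal positive elements. Moreover $\rk_\tau(xy)\le\min\{\rk_\tau(x),\rk_\tau(y)\}$.

{\rm (ii)} The rank $\rk_\tau(x)$ is affine in $\tau$ and jointly lower semicontinuous in $(\tau,x)$.

{\rm (iii)} $\rk_\tau\left(\begin{smallmatrix}x&z\\0&y\end{smallmatrix}\right)\ge\rk_\tau(x)+\rk_\tau(y)$.

{\rm (iv)} For $\theta>0$, the set $\{x\in E(A):\nu_X(x)<\theta\}$ is open. For each $x$ in it and all small $\lambda>0$, we have $\rk_\tau((|x|-\lambda)_+)>1-\theta$ for all $\tau\in X$.
\end{prop}

\begin{proof}
Part (i) holds because $d_\tau$ is a dimension function. Part (ii) holds because $\tau(f_\ep(x^*x))$ is affine in $\tau$ and jointly continuous. For (iii), multiplication by invertible scalar matrices replaces $z$ by $tz$ for any $t>0$ without changing the rank. Let $t\to0$ and use (ii). Part (iv) follows from (ii) and the compactness of $X$.
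\end{proof}

\begin{df}\label{seq}
Let $A$ be unital and $X\subset\QT(A)$ compact and nonempty. Put $\|x\|_{2,X}=\sup_{\tau\in X}\tau(x^*x)^{1/2}$. By \cite[Lemma 3.5]{Haa}, the function $\|\cdot\|_{2,X}^{2/3}$ is subadditive and invariant under adjoints, and $\|xy\|_{2,X}\le\|x\|\,\|y\|_{2,X}$. Hence
\[
J_X=\{\{x_j\}\in l^\infty(A):\|x_j\|_{2,X}\to0\}
\]
is a closed ideal. Put $A_X=l^\infty(A)/J_X$. Constant sequences give a unital $*$-homomorphism $A\to A_X$. The \emph{uniform tracial completion} $\ol A^X$ is the $C^*$-subalgebra of $A_X$ given by the bounded $\|\cdot\|_{2,X}$-Cauchy sequences (see \cite{Oz,CCEGSTW} for traces).

For $\tau_j\in X$ and a free ultrafilter $\mathcal U$, the quasitrace $\{x_j\}\mapsto\lim_{\mathcal U}\tau_j(x_j)$ vanishes on $J_X$, so it descends to $A_X$ (\cite[Section 3]{Haa}). We call it a \emph{limit quasitrace}. Let $X_\infty\subset\QT(A_X)$ be the closure of the set of limit quasitraces. Each element of $X_\infty$ induces an element of $X$ on $A$.

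If $\{x_j\}$ represents $x$, then $\|x\|_{2,X_\infty}=\limsup_j\|x_j\|_{2,X}$. So $\|\cdot\|_{2,X_\infty}$ vanishes only at $0$, and an element of $\ol A^X$ is the limit of any of its representing sequences. It follows that a bounded Cauchy sequence in $\ol A^X$ is asymptotic to a bounded Cauchy sequence in $A$, and therefore converges in $\ol A^X$.

For an arbitrary \CA\ $A$ with $\QT(A)\neq\emptyset$, the trace-kernel ideal of \cite{Fu} is $J_A=l^\infty(A)\cap J_X$, where $X=\QT(\wtd A)$. Thus $l^\infty(A)/J_A$ is a closed ideal of $\wtd A_X$.
\end{df}

\begin{thm}\label{AW}
{\rm (\cite[Theorem I.4.1]{BH}, \cite[Sections 3 and 4]{Haa})}
Let $A$ be unital and let $\tau$ be an extreme point of $\QT(A)$. There are a finite $AW^*$-factor $M_\tau$, a faithful normal quasitrace $\bar\tau$ on it, and a unital $*$-homomorphism $\pi_\tau:A\to M_\tau$ with $\tau=\bar\tau\circ\pi_\tau$. Every element of $M_\tau$ is the $\|\cdot\|_{2,\bar\tau}$-limit of the image of a bounded sequence in $A$. On bounded sets, the algebraic operations, continuous functional calculus and $\bar\tau$ are continuous for $\|\cdot\|_{2,\bar\tau}$.
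\end{thm}

When $\tau$ is a trace, $M_\tau$ is the GNS factor. In general, projections in $M_\tau$ are compared by $\bar\tau$, and there are two cases (\cite{Ber}). If $M_\tau\cong M_n(\C)$, we write $\dim\tau=n$, and then $\pi_\tau$ is an irreducible representation. Otherwise $M_\tau$ is of type II$_1$, and we write $\dim\tau=\infty$. In that case $M_\tau$ contains a projection of quasitrace $1/N$ for every $N\in\N$.

\begin{df}
(\cite{FL}, \cite[Sections 3 and 4]{Fu})
Let $\TQT(A)$ be the cone of quasitraces on $\Ped(A\otimes\K)$. Let $\Aff_+(\TQT(A))$ consist of $0$ and the continuous, additive, homogeneous real functions that are strictly positive away from $0$. Let $\LAff_+(\TQT(A))$ consist of the suprema of increasing sequences of such functions. The canonical map $\Gamma$ sends $[a]\in\Cu(A)$ to the function $\tau\mapsto d_\tau(a)$.

Suppose that $A$ is algebraically simple with $\QT(A)\ne\emptyset$, and let $\Omega$ be the closure of $\QT(A)$ in $\TQT(A)$. Then $\Omega$ is compact, $0\notin\Omega$ and $\TQT(A)=\R_+\Omega$. The \emph{tracial oscillation} of $c\in\Ped(A\otimes\K)_+$ is
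\[
\omega(c)=\lim_{\ep\to0}\ \sup_{\tau\in\Omega}\big(d_\tau(c)-\tau(f_\ep(c))\big).
\]
It is zero exactly when $\Gamma([c])$ is continuous (\cite[Proposition 3.8]{Fu}). The algebra $A$ has \emph{tracial approximate oscillation zero} if for all $a\in\Ped(A\otimes\K)_+$ and $\ep>0$ there is $c\in\Her(a)_+$ with $\|c\|\le\|a\|$, $\omega(c)<\ep$ and $\sup_{\tau\in\Omega}\tau((a-c)^2)<\ep^2$. The term also applies to any \CA\ stably isomorphic to such an $A$.
\end{df}

\section{Nullity and the Ranks of Tracial Algebras}

In this section $A$ is unital and $X\subset\QT(A)$ is compact and nonempty.

\begin{df}
A tuple space $E(A)$ is \emph{generically nonsingular on $X$} if $\{x\in E(A):\nu_X(x)=0\}$ is norm dense. By Proposition \ref{rk}(iv) and Baire's theorem, it is equivalent to require that $\{x:\nu_X(x)<\theta\}$ be dense for every $\theta>0$.
\end{df}

The next lemma enlarges a small lower bound for $|x|$ at a cost that does not depend on that bound.

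\begin{lem}\label{push}
Let $x\in E(A)$, $\ep>0$, and $\lambda=2^{-j}\ep$ with $j\in\N$. There is $x'\in E(A)$ with $\|x'-x\|\le3\ep$ and
\[
(|x|-\lambda)_+\lesssim(|x'|-\ep)_+ .
\]
If $|x|\ge\lambda$, then also $|x'|\ge\ep$.
\end{lem}

\begin{proof}
We show how to pass from $\lambda$ to $2\lambda$ at a cost of $3\lambda$. Repeating this step $j$ times proves the lemma.

Let $P=\max(|x|,\lambda)^{-1}$, so that $\|x_iP\|\le1$. Put $z_i=x_iP$ if $E(A)=A^s$, and $z_i=x_iP+Px_i$ if $E(A)=(A_{sa})^s$. Then $x'=x+\frac32\lambda z$ lies in $E(A)$ and $\|x'-x\|\le3\lambda$.

The sum $\sum_i(x_i^*z_i+z_i^*x_i)$ equals $2|x|^2P$ in the first case and $2|x|^2P+2\sum_ix_iPx_i$ in the second. Dropping positive terms gives
\[
|x'|^2\ge|x|^2+3\lambda|x|^2P=\chi(|x|),\qquad\text{where }\chi(t)=t^2+\frac{3\lambda t^2}{\max(t,\lambda)}.
\]
The function $\chi$ is strictly increasing and $\chi(\lambda)=4\lambda^2$. Therefore
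\[
(|x|-\lambda)_+\sim(\chi(|x|)-4\lambda^2)_+\lesssim(|x'|^2-4\lambda^2)_+\sim(|x'|-2\lambda)_+ ,
\]
and $|x|\ge\lambda$ implies $|x'|\ge2\lambda$.
\end{proof}

\begin{rem}
If $\RR(A)\le r$, the lemma puts every self-adjoint $(r+1)$-tuple within $4\ep$ of one with $|x'|\ge\ep$. So real rank at most $r$ passes to products and ultraproducts of unital \CAs. By lifting, it also passes from an ultrapower to the algebra. Hence it is axiomatizable, which was asked in \cite[Question 3.9.3]{FHL}. The corresponding result for stable rank is due to Farah and R{\o}rdam (\cite{FR}).
\end{rem}

\begin{thm}\label{seqthm}
If $E(A)$ is generically nonsingular on $X$, then the unimodular tuples are dense in $E(A_X)$.
\end{thm}

\begin{proof}
Let $\ep>0$, and represent $x\in E(A_X)$ by a bounded sequence $\{x_j\}$ in $E(A)$. We may choose it with $\nu_X(x_j)=0$ for all $j$. Proposition \ref{rk}(iv) and Lemma \ref{push} give $x_j'\in E(A)$ with $\|x_j'-x_j\|\le3\ep$ and $\rk_\tau((|x_j'|-\ep)_+)>1-1/j$ for all $\tau\in X$.

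The element $(\ep-|x_j'|)_+$ is orthogonal to $(|x_j'|-\ep)_+$, so its rank is less than $1/j$ on $X$. Hence $\{(\ep-|x_j'|)_+\}\in J_X$. The class $x'$ of $\{x'_j\}$ therefore satisfies $|x'|\ge\ep$ and $\|x'-x\|\le3\ep$.
\end{proof}

\begin{thm}\label{complthm}
If $A_{sa}$ is generically nonsingular on $X$, then $\ol A^X$ has real rank zero. If $A$ is generically nonsingular on $X$, then $\ol A^X$ has stable rank one.
\end{thm}

\begin{proof}
Let $M=\ol A^X$, let $Y$ be the set of restrictions to $M$ of the elements of $X_\infty$, and let $E(A)$ be $A_{sa}$ or $A$ accordingly.

\emph{Step 1. If $x\in E(M)$ and $\nu_Y(x)=0$, then $x=u|x|$ for a unitary $u\in E(M)$.}
Consider the contractions $u_\dt=x\max(|x|,\dt)^{-1}\in E(M)$. For $0<\dt'<\dt$, both $|u_\dt-u_{\dt'}|^2$ and $1-u_\dt^*u_\dt$ lie between $0$ and $1-f_\dt(|x|)$. By Dini's theorem, $\sigma(1-f_\dt(|x|))\to0$ uniformly for $\sigma\in Y$. So $u_\dt$ converges in $\|\cdot\|_{2,Y}$ to some $u\in E(M)$ with $u^*u=1$. Since $\|u_\dt|x|-x\|\le\dt$, we have $u|x|=x$. Finally $\sigma(1-uu^*)=0$ for all $\sigma\in Y$, so $u$ is unitary.

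In this situation $x+\ep u=u(|x|+\ep)$ is an invertible element of $E(M)$, and its inverse has norm at most $1/\ep$. So the theorem follows from the next step.

\emph{Step 2. $E(M)$ is generically nonsingular on $Y$.}
Let $x\in E(M)$ and $\ep,\theta>0$. By hypothesis there is $a$ in the image of $E(A)$ with $\nu_Y(a)=0$ such that $z=x-a$ satisfies $16\|z\|_{2,Y}^2<\theta\ep^2$. Write $a=u|a|$ as in Step 1. Put $z_2=zf_{\ep/4}(|z|)$ and $z_1=z-z_2$.

Then $\|z_1\|\le\ep/2$, so $a+\ep u+z_1$ is invertible. By Chebyshev's inequality, $\rk_\sigma(z_2)\le16\ep^{-2}\|z\|_{2,Y}^2$ for all $\sigma\in Y$. Since $x+\ep u=(a+\ep u+z_1)+z_2$, subadditivity of rank gives $\nu_Y(x+\ep u)<\theta$.
\end{proof}

\section{General Position in $C^*$-Algebras of Finite Real Rank}

Throughout this section $A$ is unital. We first construct approximate matrix units at one extreme quasitrace. The lemma is a variant of Edwards' condition (see \cite[Section 4]{T20}).

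\begin{lem}\label{units}
Let $\tau\in\QT(A)$ be extreme, and suppose that $M_\tau$ has a projection $p$ with $\bar\tau(p)=1/N$. Let $a_1,\dots,a_\ell\in A_+$ and $k_1,\dots,k_\ell\in\N$ satisfy $k_j/N\le d_\tau(a_j)$, and let $\eta>0$. Then there are $e_0,e_1,e_2\in A_+^1$ and $x_{j,i}\in\ol{a_jA}$, for $1\le j\le\ell$ and $1\le i\le k_j$, such that
\[
e_1e_0=e_0,\qquad e_2e_1=e_1,\qquad \rk_\tau(e_0)>\tfrac1N-\eta,\qquad x_{j,i}^*x_{j,i'}=\dt_{i,i'}e_2 .
\]
\end{lem}

\begin{proof}
Let $q_j\in M_\tau$ be the support projection of $\pi_\tau(a_j)$. By normality, $\bar\tau(q_j)=d_\tau(a_j)$ and $\pi_\tau(f_\dt(a_j))\to q_j$ in $\|\cdot\|_{2,\bar\tau}$ as $\dt\to0$. By comparison of projections, there are $\bar y_{j,i}\in q_jM_\tau$ with $\bar y_{j,i}^*\bar y_{j,i'}=\dt_{i,i'}p$. Theorem \ref{AW} then gives bounded sequences $y_{j,i}^{(n)}\in\ol{a_jA}$ whose images converge to $\bar y_{j,i}$.

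Put $K=\sum_jk_j$, $\gamma=1/(2K)$, $g(t)=(1-t/\gamma^2)_+$, and
\[
d_n=\sum_j\sum_{i,i'}\big|(y_{j,i}^{(n)})^*y_{j,i'}^{(n)}-\dt_{i,i'}1\big|^2 .
\]
Then $\pi_\tau(d_n)\to K(1-p)$, so $\pi_\tau(g(d_n))\to p$. Fix $n$ such that $e=g(d_n)$ satisfies $\tau(e)>1/N-\eta$. Let $Y_j$ be the row with entries $y_{j,i}^{(n)}$, and let $\bar e\in A^{**}$ be the support projection of $e$.

Each entry $z$ of $Y_j^*Y_j-1$ satisfies $z^*z\le d_n$, so $\|z\bar e\|\le\gamma$. Since $k_j\gamma\le1/2$, it follows that
\[
(e\otimes1_{k_j})\,Y_j^*Y_j\,(e\otimes1_{k_j})\ge\tfrac12\,e^2\otimes1_{k_j}.
\]
Hence $e\otimes1_{k_j}\lesssim Y_jY_j^*\lesssim a_j$.

Choose $\dt>0$ with $d_\tau(f_{4\dt}(e))>1/N-\eta$. Put $e_0=f_{4\dt}(e)$, $e_1=f_{2\dt}(e)$ and $e_2=f_\dt(e)$. R{\o}rdam's lemma gives rows $X_j$ with $X_j^*X_j=e_2\otimes1_{k_j}$ and $X_jX_j^*\in\Her(a_j)$. Their entries are the required $x_{j,i}$.
\end{proof}

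The next lemma constructs a Schur complement without using projections.

\begin{lem}\label{schur}
Let $x_0\in A$ and $\ep>0$, and put
\[
a_L=(\ep-x_0x_0^*)_+,\qquad a_R=(\ep-x_0^*x_0)_+,\qquad b=f_{2\ep}(x_0x_0^*).
\]
For every $x$ in some neighbourhood of $x_0$ there is $S\in A$ such that
\[
\rk_\sigma(x+y)\ge\rk_\sigma(b)+\rk_\sigma(S+y)
\]
for all $y\in\ol{a_LAa_R}$ and all $\sigma\in\QT(A)$.
\end{lem}

\begin{proof}
Let $G=\varphi(x_0^*x_0)x_0^*$, where $\varphi(t)=f_\ep(t)/t$ and $\varphi(0)=0$. Then $x_0G=f_\ep(x_0x_0^*)$, so $bx_0G=b$. For $y\in\ol{a_LAa_R}$ we have $by=0$ and $yG=0$.

Suppose that $\|x-x_0\|\,\|G\|<1$. Then $Z=1+(x-x_0)G$ is invertible and $bxG=bZ$. Put $K=GZ^{-1}$ and $S=x-xKx$. Then $bxK=b$, $bS=0$ and $yK=0$. Therefore
\[
\begin{pmatrix}1\\ b\end{pmatrix}(x+y)\begin{pmatrix}1-Kx&K\end{pmatrix}
=\begin{pmatrix}S+y&(x+y)K\\0&b\end{pmatrix}.
\]
Now apply Proposition \ref{rk}(i) and (iii).
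\end{proof}

Finite real rank enters through the following lemma.

\begin{lem}\label{fold}
Let $m,N,k\in\N$ satisfy $\RR(A)\le m-1$ and $k^2\ge mN$. Let $e_0,e_1,e_2\in A_+^1$ satisfy $e_1e_0=e_0$ and $e_2e_1=e_1$. Suppose that $v_1,\dots,v_N$, $u_1,\dots,u_k$, $w_1,\dots,w_k\in A$ satisfy
\[
v_i^*v_{i'}=\dt_{i,i'}e_2,\qquad u_p^*u_{p'}=\dt_{p,p'}e_2,\qquad w_q^*w_{q'}=\dt_{q,q'}e_2 .
\]
Then for every $S\in A$ there is $y_0\in\sum_{p,q}u_pAw_q^*$, of arbitrarily small norm, such that $y=y_0$ satisfies
\begin{equation}\label{gain}
2mN\,\rk_\sigma(S+y)\ge(mN+1)\,\rk_\sigma(e_0)-m\qquad\text{for all }\sigma\in\QT(A).
\end{equation}
If $u_p^*w_q=0$ for all $p,q$, then \eqref{gain} also holds for $y=y_0+y_0^*$.
\end{lem}

\begin{proof}
Fix an injection $(l,i)\mapsto(p(l,i),q(l,i))$ from $\{1,\dots,m\}\times\{1,\dots,N\}$ into $\{1,\dots,k\}^2$. Define
\[
S_{l,i}=u_{p(l,i)}^*\,S\,w_{q(l,i)},\qquad
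t_l=\sum_{i=1}^N\big(v_iS_{l,i}v_1^*+v_1S_{l,i}^*v_i^*\big)\in A_{sa}.
\]
Since $\RR(A)\le m-1$, there are $h_1,\dots,h_m\in A_{sa}$ of arbitrarily small norm such that $H=\sum_l(t_l+h_l)^2$ is invertible. Put
\[
z_{l,1}=\tfrac12v_1^*h_lv_1,\qquad z_{l,i}=v_i^*h_lv_1\ \ (i\ge2),\qquad
y_0=\sum_{l,i}u_{p(l,i)}\,z_{l,i}\,w_{q(l,i)}^* .
\]
Then $\|y_0\|\le mN\max_l\|h_l\|$. If all $u_p^*w_q$ vanish, then $u_p^*y_0^*w_q=0$. So for either choice of $y$,
\[
S_{l,i}':=u_{p(l,i)}^*(S+y)w_{q(l,i)}=S_{l,i}+e_2z_{l,i}e_2 .
\]
Let $\xi_l=(t_l+h_l)v_1e_1$. Using $e_2e_1=e_1$, we compute
\[
e_1v_1^*\xi_l=e_1\big(S_{l,1}'+(S'_{l,1})^*\big)e_1,\qquad
e_1v_i^*\xi_l=e_1S_{l,i}'e_1\quad(i\ge2).
\]
Fix $\sigma\in\QT(A)$ and write $\rk=\rk_\sigma$. These formulas show that
\begin{equation}\label{entry}
\rk(e_1v_i^*\xi_l)\le2\,\rk(S+y)\qquad\text{for all }l,i.
\end{equation}

Let $V$ be the row $(v_1,\dots,v_N)$, and put $P=V(e_1\otimes1_N)V^*$ and $Q=V(e_0\otimes1_N)V^*$. These are positive contractions with $PQ=Q$ and $V^*QV=e_0\otimes1_N$. Hence $\rk(1-P)\le1-\rk(Q)\le1-N\rk(e_0)$. Since $\xi_l=(1-P)\xi_l+\sum_iv_i(e_1v_i^*\xi_l)$, inequality \eqref{entry} gives
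\[
\rk(\xi_l)\le1-N\rk(e_0)+2N\rk(S+y).
\]
On the other hand, $v_1e_1=H^{-1}\sum_l(t_l+h_l)\xi_l$ and $e_0=v_1^*(v_1e_1)e_0$. Thus
\[
\rk(e_0)\le\sum_{l=1}^m\rk(\xi_l)\le m-mN\rk(e_0)+2mN\rk(S+y),
\]
which is \eqref{gain}.
\end{proof}

\begin{thm}\label{generic}
Let $A$ be a separable unital \CA\ with $\RR(A)\le r<\infty$, and let $E$ be $A$ or $A_{sa}$. For all $x$ outside a meagre subset of $E$,
\begin{equation}\label{bound}
\nu_\tau(x)\le3\sqrt{\frac{r+1}{\dim\tau}}\qquad\text{for every extreme }\tau\in\QT(A).
\end{equation}
The right-hand side is read as $0$ when $\dim\tau=\infty$.
\end{thm}

\begin{proof}
Fix a countable base $\mathcal O$ for the topology of $E$. Fix a countable family $\mathcal V$ of compact subsets of $\QT(A)$ that contains a neighbourhood base at every point. For $O\in\mathcal O$, $V\in\mathcal V$ and $\theta\in\mathbb Q$, put
\[
F(O,V,\theta)=\{x\in O:\rk_\sigma(x)\le\theta\text{ for some }\sigma\in V\}.
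\]
By Proposition \ref{rk}(ii) this set is relatively closed in $O$, so it is nowhere dense if its interior is empty. There are only countably many such sets. It therefore suffices to show that each $x_0\in E$ violating \eqref{bound} lies in one with empty interior.

Let $m=r+1$, and suppose that \eqref{bound} fails for $x_0$ at $\tau$. Let $N=\dim\tau$ if this is finite, and otherwise take $N$ large. Then $M_\tau$ has a projection of quasitrace $1/N$, and $\nu_\tau(x_0)\ge3\sqrt{m/N}$. Since $\nu_\tau(x_0)\le1$, this forces $\sqrt{mN}\ge3$. So $k=\lceil\sqrt{mN}\,\rceil$ satisfies
\[
k^2\ge mN,\qquad 2k/N\le\nu_\tau(x_0).
\]
Put
\[
c=\frac1{4mN^2},\qquad\eta=\frac1{2N(mN+1)}.
\]
Choose $\ep>0$ so small that the element $b$ of Lemma \ref{schur} satisfies $\rk_\tau(b)>\rk_\tau(x_0)-c/2$. The elements $a_L$ and $a_R$ of that lemma have rank at least $\nu_\tau(x_0)$ at $\tau$.

Apply Lemma \ref{units} to $1,a_L,a_R$ with the multiplicities $N,2k,2k$. This gives $e_0,e_1,e_2$ and elements $v_i\in A$, $u_p\in\ol{a_LA}$, $w_q\in\ol{a_RA}$ as in Lemma \ref{fold}. If $E=A_{sa}$, then $a_L=a_R$. In that case we take the $u_p$ and the $w_q$ to be the two halves of a single family of size $2k$, so that $u_p^*w_q=0$. The set
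\[
W=\{\sigma\in\QT(A):\rk_\sigma(e_0)>1/N-\eta,\ \ \rk_\sigma(b)>\rk_\tau(x_0)-c/2\}
\]
is an open neighbourhood of $\tau$. Choose $V\in\mathcal V$ with $\tau\in V\subset W$. Choose $O\in\mathcal O$ containing $x_0$ and contained in the neighbourhood given by Lemma \ref{schur}. Choose a rational $\theta$ with $\rk_\tau(x_0)\le\theta<\rk_\tau(x_0)+c/2$. Then $x_0\in F(O,V,\theta)$.

Let $x\in O$, and let $S$ be given by Lemma \ref{schur}. Lemma \ref{fold} gives $y\in E\cap\ol{a_LAa_R}$ of arbitrarily small norm satisfying \eqref{gain}. For $\sigma\in W$, the right-hand side of \eqref{gain} exceeds $1/(2N)$, so $\rk_\sigma(S+y)>c$. Hence
\[
\rk_\sigma(x+y)\ge\rk_\sigma(b)+\rk_\sigma(S+y)>\rk_\tau(x_0)+c/2>\theta\qquad\text{for all }\sigma\in V .
\]
Thus $x+y\notin F(O,V,\theta)$, and this set has empty interior.
\end{proof}

\begin{rem}
For $r\ge1$, the bound \eqref{bound} is optimal up to the constant. Let $r\le n$ and $k=\lfloor\sqrt{rn}\rfloor$. Let $B$ be the unit ball of $M_k(\C)_{sa}$, and let $A=C(B,M_n(\C))$. By \cite{BE}, $\RR(A)=\lceil k^2/(2n-1)\rceil\le r$.

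If $x\in A_{sa}$ is close to the function $t\mapsto t\oplus1_{n-k}$, then the Schur complement $x_{11}-x_{12}x_{22}^{-1}x_{21}$ is close to the identity map of $B$. By Brouwer's theorem it vanishes somewhere. At that point $x$ has nullity $k/n\ge\frac12\sqrt{r/n}$.
\end{rem}

\begin{cor}\label{nonsep}
Let $D$ be a unital \CA\ with $\RR(D)\le r<\infty$, and let $x\in E(D)$ be unimodular modulo $I_n(D)$. Then $x$ is a norm limit of tuples $x'\in E(D)$ such that
\[
\nu_\tau(x')\le3\sqrt{(r+1)/n}\qquad\text{for all }\tau\in\QT(D).
\]
\end{cor}

\begin{proof}
Quasitraces restrict to unital subalgebras, so by Proposition \ref{LS} we may assume that $D$ is separable. By Theorem \ref{generic} and Baire's theorem, we can perturb the first coordinate of $x$ so that it satisfies \eqref{bound}. If the perturbation is small, the new tuple $x'$ is still unimodular modulo $I_n(D)$.

Let $\tau$ be extreme. If $\dim\tau\le n$, then $\pi_\tau(|x'|)$ is invertible, so $\nu_\tau(x')=0$. If $\dim\tau>n$, then $\nu_\tau(x')\le\nu_\tau(x_1')\le3\sqrt{(r+1)/n}$. The function $\tau\mapsto\nu_\tau(x')$ is affine and upper semicontinuous. By Bauer's maximum principle, the bound holds on all of $\QT(D)$.
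\end{proof}

\section{Finite Real Rank Implies Tracial Approximate Oscillation Zero}

\begin{prop}\label{transfer}
Let $A$ be unital, let $X\subset\QT(A)$ be compact and nonempty, and let $E(A)$ be a tuple space. Assume the following.

{\rm (a)} The canonical map $A\to A_X$ is a composition of unital $*$-homomorphisms $A\to D\to A_X$ with $\RR(D)<\infty$.

{\rm (b)} For every $n$ with $I_n(A)\ne A$, the unimodular tuples are dense in $E(A/I_n(A))$.

\noindent Then $E(A)$ is generically nonsingular on $X$.
\end{prop}

\begin{proof}
Let $x\in E(A)$ and $\ep,\theta>0$. Choose $n$ with $3\sqrt{(\RR(D)+1)/n}<\theta$. By (b), after a small perturbation we may assume that $x$ is unimodular modulo $I_n(A)$. Its image in $E(D)$ is then unimodular modulo $I_n(D)$.

By Corollary \ref{nonsep}, some $y\in E(D)$ at distance less than $\ep$ from this image satisfies $\nu_\sigma(y)<\theta$ for all $\sigma\in\QT(D)$. Represent the image of $y$ in $E(A_X)$ by tuples $y_j\in E(A)$ with $\|y_j-x\|<\ep$.

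Suppose that for each $j$ there is $\tau_j\in X$ with $\nu_{\tau_j}(y_j)\ge\theta$. Then $\tau_j(1-f_\dt(|y_j|))\ge\theta$ for all $j$ and all $\dt>0$. A limit quasitrace of the $\tau_j$ therefore pulls back to some $\sigma\in\QT(D)$ with $\nu_\sigma(y)\ge\theta$, a contradiction. So $\nu_X(y_j)<\theta$ for some $j$.
\end{proof}

\begin{thm}\label{formula}
{\rm (Theorem A, first part)}
Let $A$ be a \CA\ with $\QT(A)\ne\emptyset$, and let $B=l^\infty(A)/J_A$. If $A$ or $B$ has finite real rank, then
\[
\RR(B)=\sup_n\RR(A/I_n(A)),\qquad\sr(B)=\sup_n\sr(A/I_n(A)).
\]
\end{thm}

\begin{proof}
Let $X=\QT(\wtd A)$ and $C_n=\wtd A/I_n(\wtd A)$. Then $C_n$ is the unitization of $A/I_n(A)$. The algebra $B$ is a closed ideal of $\wtd A_X$, and $\wtd B=B+\C1\subset\wtd A_X$. The canonical map $\wtd A\to\wtd A_X$ factors through both $\wtd A$ and $\wtd B$. So condition (a) of Proposition \ref{transfer} holds for $\wtd A$.

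Suppose that the unimodular tuples are dense in $E(C_n)$ for every $n$. By Proposition \ref{transfer} and Theorem \ref{seqthm}, they are dense in $E(\wtd A_X)$. Since ranks do not increase on passing to the ideal $B$, this proves the inequality $\le$ in both formulas.

Conversely, suppose that the unimodular tuples are dense in $E(\wtd B)$. The normalized trace of each finite-dimensional irreducible representation of $\wtd A$ belongs to $X$. Hence $\|a+I_n(\wtd A)\|\le\sqrt n\,\|a\|_{2,X}$ for $a\in\wtd A$, and there is a unital $*$-homomorphism $\wtd A_X\to l^\infty(C_n)/c_0(C_n)$.

Given $x\in E(C_n)$, lift it to $E(\wtd A)$ and approximate its image in $E(\wtd B)$ by a unimodular tuple. Map this tuple to $l^\infty(C_n)/c_0(C_n)$. All sufficiently late terms of a representing sequence in $E(C_n)$ are unimodular and close to $x$. This proves the inequality $\ge$.
\end{proof}

If $A$ is simple or has no nonzero finite-dimensional representation, then every $A/I_n(A)$ is finite-dimensional, so $\RR(B)=0$ and $\sr(B)=1$. The remaining assertion of Theorem A holds in a stronger form, with norm approximation and with oscillation exactly zero.

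\begin{thm}\label{osc}
{\rm (Theorem A, second part)}
Let $A$ be algebraically simple with $\QT(A)\ne\emptyset$, and suppose that $A$ or $l^\infty(A)/J_A$ has finite real rank. Then every $a\in\Ped(A\otimes\K)_+$ is a norm limit of elements $c$ with $0\le c\le a$ and $\omega(c)=0$. In particular, $A$ has tracial approximate oscillation zero.
\end{thm}

\begin{proof}
Let $X=\QT(\wtd A)$. The preceding proof shows that $\wtd A_X$ has real rank zero, and hence so does $M_n(\wtd A_X)$. This is the tracial sequence algebra of $M_n(\wtd A)$ for the normalized extensions of the quasitraces in $X$. The subhomogeneous quotients of $M_n(\wtd A)$ are finite-dimensional. So Proposition \ref{transfer} shows that
\begin{equation}\label{Gn}
G_n=\{h\in M_n(\wtd A)_{sa}:\rk_\tau(h)=n\text{ for all }\tau\in X\}
\end{equation}
is dense in $M_n(\wtd A)_{sa}$.

For $h\in G_n$, the lower semicontinuous functions $\tau\mapsto d_\tau(h_+)$ and $\tau\mapsto d_\tau(h_-)$ on $X$ have constant sum, so both are continuous. By Dini's theorem, $\omega(c)=0$ for every $c\in M_n(A)_+$ with $c\sim h_+$.

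Let $a\in M_n(A)_+$ and $\ep>0$. Choose $h\in G_n$ with $a-3\ep\le h\le a-\ep$. The scalar part of $h$ is negative, so $g=\min(h_+/\ep,1)$ lies in $M_n(A)$. Put $c=a^{1/2}ga^{1/2}\le a$. Since
\[
\ep g\le g^{1/2}(h+\ep)g^{1/2}\le g^{1/2}ag^{1/2}\le\|a\|g,
\]
we have $c\sim g\sim h_+$, and so $\omega(c)=0$. Moreover
\[
0\le(1-g)^{1/2}a(1-g)^{1/2}\le(1-g)(h+3\ep)\le4\ep ,
\]
which gives $\|a-c\|\le4\ep$.

Now let $a\in\Ped(A\otimes\K)_+$. We have $(a-\ep)_+=z^*z$ with $zz^*\in M_n(A)$ for some $n$. The polar decomposition of $z$ gives an isomorphism $\Her(zz^*)\to\Her(z^*z)$ that sends $zz^*$ to $z^*z$ and preserves all quasitraces. The previous case therefore gives $0\le c\le(a-\ep)_+$ with $\omega(c)=0$ and $\|a-c\|\le5\ep$.

Finally, $\tau((a-c)^2)\le\|a-c\|\,\tau(a)$, and $\tau(a)$ is bounded on the compact set $\Omega$. So $A$ has tracial approximate oscillation zero.
\end{proof}

\begin{rem}\label{recover}
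Let $A$ be $\sigma$-unital and simple with $\TQT(A)\ne\{0\}$, and let $0\ne e\in\Ped(A)_+$. Then $\Her(e)$ is algebraically simple (\cite[Proposition A.1]{Fu}) and stably isomorphic to $A$ (\cite{Br}). So $A$ has tracial approximate oscillation zero as soon as one such $\Her(e)$ has finite real rank. Stable rank one passes to $\Her(e)$, and we recover \cite[Theorem A]{Fu}. For unbounded quasitraces the hypothesis has to be placed on $\Her(e)$, because every stable \CA\ has stable rank at most two (\cite{Rff}).
\end{rem}

\begin{thm}\label{dich}
{\rm (Theorem B)}
Let $A$ be unital with no nonzero finite-dimensional representation, and let $X\subset\QT(A)$ be compact and nonempty. The following are equivalent, and they hold if $\RR(A)<\infty$.

{\rm (i)} $A_{sa}$ is generically nonsingular on $X$.

{\rm (ii)} $A$ is generically nonsingular on $X$.

{\rm (iii)} $\ol A^X$ and $A_X$ have real rank zero.

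{\rm (iv)} $\ol A^X$ and $A_X$ have stable rank one.

{\rm (v)} At least one of $\ol A^X$ and $A_X$ has finite real rank or finite stable rank.
\end{thm}

\begin{proof}
Theorems \ref{seqthm} and \ref{complthm} give (i)$\Rightarrow$(iii) and (ii)$\Rightarrow$(iv). Each of (iii) and (iv) implies (v).

Suppose that (v) holds or that $\RR(A)<\infty$. Finite stable rank implies finite real rank, so condition (a) of Proposition \ref{transfer} holds with $D$ equal to one of $A$, $\ol A^X$ and $A_X$. Condition (b) is vacuous. Hence (i) and (ii) hold.
\end{proof}

\begin{rem}\label{toms}
The finiteness assumption cannot be removed, even for simple AH algebras. Let $A$ be Toms's unital simple AH algebra without uniform property $\Gamma$ (\cite{Toms26}). By \cite[Theorem 2.3]{Vac}, its uniform tracial ultrapower does not have real rank zero. That ultrapower is a quotient of $l^\infty(A)/J_A$. So Theorem \ref{dich} shows that $A$, $l^\infty(A)/J_A$ and the uniform tracial completion of $A$ all have infinite real rank.
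\end{rem}

\section{Applications}

A unital \CA\ of finite stable rank has finite real rank. By Proposition \ref{rc}, so does a unital \CA\ of finite radius of comparison in the sense of \cite{Toms06}. Corollary C therefore follows from the three theorems of this section.

In the first proof we divide projections by Zhang's method, as Vaccaro does in \cite[Lemma 2.1]{Vac}.

\begin{thm}\label{ranks}
Let $A$ be a non-elementary algebraically simple \CA\ with $\QT(A)\ne\emptyset$. If $A$ or $l^\infty(A)/J_A$ has finite real rank, then $\Gamma:\Cu(A)\to\LAff_+(\TQT(A))$ is surjective.
\end{thm}

\begin{proof}
Let $X=\QT(\wtd A)$. By Theorem \ref{formula}, $B=l^\infty(A)/J_A$ has real rank zero. Below, $\sigma$ ranges over $X_\infty$, and we identify elements of $A$ with their images in $B$.

\emph{Step 1. Given $a\in M_n(A)_+$ and $\ep>0$, there is a positive matrix $b$ over $A$ with $\omega(b)=0$ and $|d_\tau(b)-\tau(a)|<3\ep$ for all $\tau\in X$.}

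Approximate $a$ to within $\ep/n$ by $k^{-1}\sum_jm_jp_j$, where $k,m_j\in\N$ and the $p_j$ are orthogonal projections in $\ol{aM_n(B)a}$. The projection $p=\bigoplus_jp_j\otimes1_{m_j}$ satisfies $|\sigma(a)-\sigma(p)/k|\le\ep$.

By Glimm's lemma there is a nonzero $e\in A_+$ with $d_\tau(e)\le\ep$ for all $\tau\in X$. Since $A$ is simple, the entries of $p$ lie in the closed ideal of $B$ generated by $e$. The algebra $\ol{eBe}$ has an approximate unit of projections. So there are a projection $q\in\ol{eBe}$ and $\ell\in\N$ with $p\lesssim q\otimes1_{\ell k}$. Note that $\sigma(q)\le\ep$.

By Zhang's decomposition lemma for real rank zero (\cite[Lemma 1.1]{Zh}), $p$ is a sum of orthogonal projections $q_1\lesssim q_2\lesssim\cdots\lesssim q_{\ell k}\lesssim q$, some of which may be zero. Put $p'=q_k+q_{2k}+\cdots+q_{\ell k}$. Then $\sigma(p)\le k\sigma(p')\le\sigma(p)+k\sigma(q)$, and hence $|\sigma(p')-\sigma(a)|\le2\ep$.

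Represent $p'$ by a sequence $c_j\in M_{n'}(A)_+^1$. Choose $h_j$ in the dense set $G_{n'}$ of \eqref{Gn} with $\|h_j-(c_j-\frac12)\|<\frac14$, and put $b_j=(h_j)_+\in M_{n'}(A)$. Then $\omega(b_j)=0$ and
\[
(c_j-\tfrac34)_+\lesssim b_j\lesssim(c_j-\tfrac14)_+ .
\]
Since $p'$ is a projection, it follows that $\lim_{\mathcal U}d_{\tau_j}(b_j)=\sigma(p')$ whenever $\sigma$ is the limit quasitrace of a sequence $\tau_j\in X$ along $\mathcal U$. If every $b_j$ failed the required estimate at some $\tau_j$, we would get $|\sigma(p')-\sigma(a)|\ge3\ep$. So some $b_j$ works.

\emph{Step 2. Every $f\in\Aff_+(\TQT(A))$ is a uniform limit on $\Omega$ of continuous rank functions.}

By \cite[Theorem 5.7]{ERS} (see \cite[Proposition 4.4]{Fu} and its proof), $f$ is the supremum of an increasing sequence of functions $\tau\mapsto\tau(a_j)$ with $a_j\in\Ped(A\otimes\K)_+$. By Dini's theorem, $f$ is uniformly approximated on $\Omega$ by functions $\tau\mapsto\tau((a_j-\dt)_+)$. Each of these has the form $\tau\mapsto\tau(a)$ with $a\in M_n(A)_+$. Now apply Step 1.

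\emph{Step 3.} Let $0\ne f\in\LAff_+(\TQT(A))$. Write $f=\sup_nF_n$ with $F_n\in\Aff_+(\TQT(A))$. After multiplying by $1-2^{-n}$ and discarding initial terms, we may assume that $0<F_1<F_2<\cdots$ on $\Omega$. We choose positive contractions $b_n$ with continuous rank functions such that $g_n=\sum_{i\le n}\Gamma([b_i])$ satisfies $F_n<g_n<F_{n+1}$ on $\Omega$. To obtain $b_n$, apply Step 2 to $\frac12(F_n+F_{n+1})-g_{n-1}$, where $g_0=0$. Then $b=\bigoplus_n2^{-n}b_n\in(A\otimes\K)_+$ satisfies $\Gamma([b])=f$.
\end{proof}

A simple \CA\ has \emph{strict comparison} if $a\lesssim b$ whenever $a,b\in\Ped(A\otimes\K)_+$ satisfy $d_\tau(a)<d_\tau(b)$ for all nonzero $\tau\in\TQT(A)$.

\begin{thm}\label{strict}
Let $A$ be a separable simple non-elementary \CA\ with $\TQT(A)\ne\{0\}$ and strict comparison. Then $A$ has stable rank one, $\Gamma$ is surjective, and $A$ is pure.
\end{thm}

\begin{proof}
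Let $0\ne e\in\Ped(A)_+$. Every nonzero $\tau\in\TQT(A)$ restricts to a nonzero bounded quasitrace on $\Her(e)$. So Proposition \ref{rc} applies to $\Her(e)$ with $\rho=0$, and $\sr(\Her(e))\le3$. By Remark \ref{recover}, $A$ has tracial approximate oscillation zero.

For separable simple \CAs\ with strict comparison, this property is equivalent to stable rank one (\cite[Theorem 1.1]{FL}). Theorem \ref{ranks}, applied to $\Her(e)$, shows that $\Gamma$ is surjective. In the presence of strict comparison, surjectivity of $\Gamma$ gives almost divisibility and hence pureness (cf.\ \cite[Proposition 5.2]{CETW}).
\end{proof}

\begin{thm}\label{gamma}
Let $A$ be a separable simple unital non-elementary nuclear \CA\ with $T(A)\ne\emptyset$, and let $M=\ol A^{T(A)}$. The following are equivalent, and they hold if $\RR(A)<\infty$.

{\rm (i)} $A$ has uniform property $\Gamma$.

{\rm (ii)} $M$ has finite real rank.

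{\rm (iii)} $M$ has stable rank one.
\end{thm}

\begin{proof}
By Theorem \ref{dich}, each of (ii) and (iii) is equivalent to $\RR(M)=0$, and this holds if $\RR(A)<\infty$.

If $\RR(M)=0$, then the uniform tracial ultrapower of $M$ has real rank zero, being a quotient of $l^\infty(M)$. It is proved in \cite{OA1} that this implies uniform property $\Gamma$ for $A$ as in the statement.

Conversely, (i) implies that $M$ has complemented partitions of unity (\cite[Theorem 1.4]{CCEGSTW}). Then $\RR(M)=0$ by \cite[Theorem A]{ET}.
\end{proof}

\appendix
\section{Appendix}

The two arguments below are standard in method and are included for completeness. The second follows R{\o}rdam's way of perturbing an element by means of Cuntz comparison (\cite{Ror}).

\begin{prop}\label{LS}
Let $D$ be unital with $\RR(D)\le r$, and let $x\in E(D)$ be unimodular modulo $I_n(D)$. There is a separable unital $C^*$-subalgebra $B\subset D$ with $\RR(B)\le r$ such that $x\in E(B)$ and $x$ is unimodular modulo $I_n(B)$.
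\end{prop}

\begin{proof}
There are $g\in D$ and an element $c$ of the algebraic ideal generated by the values of the standard polynomial of degree $2n$ such that $\|1-g|x|^2-c\|<1$. Let $B_1$ be generated by $1$, $g$, the coordinates of $x$, and the finitely many elements used to write $c$.

Given $B_j$, choose a countable dense set of self-adjoint $(r+1)$-tuples in it. For each of these tuples, choose a sequence of unimodular self-adjoint tuples in $D$ converging to it. Let $B_{j+1}$ be generated by $B_j$ and the coordinates of all the chosen tuples.

Then $B=\ol{\bigcup_jB_j}$ is separable, $\RR(B)\le r$ and $c\in I_n(B)$. The inequality above shows that $|x|^2$ is left invertible, and hence invertible, modulo $I_n(B)$.
\end{proof}

\begin{prop}\label{rc}
Let $A$ be $\sigma$-unital and let $\rho\ge0$. Suppose that positive matrices $a,b$ over $A$ satisfy $a\lesssim b$ whenever $d_\tau(a)+\rho<d_\tau(b)$ for all $\tau\in\QT(A)$. Then $\sr(A)\le\lfloor\rho\rfloor+3$.
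\end{prop}

\begin{proof}
Let $m=\lfloor\rho\rfloor+3$, and let $x\in\wtd A^{\,m}$ be a column. After a small perturbation, the scalar part of $x$ is nonzero. For all small $\ep>0$, the element $a=(3\ep-|x|)_+$ then lies in $A$. Let $e\in A$ be strictly positive, and put
\[
b=(\ep^2-xx^*)_+\in M_m(\wtd A),\qquad b'=b^{1/2}(e\otimes1_m)b^{1/2}\in M_m(A).
\]
Let $\tau\in\QT(A)$, extended to an element of $\QT(\wtd A)$. Then $d_\tau(e)=1$ and $d_\tau(b)\ge m-\rk_\tau(x)\ge m-1$. For $m\times m$ matrices $u$ and $v$, Proposition \ref{rk}(iii) and row and column operations give
\[
\rk_\tau(u)+\rk_\tau(v)\le\rk_\tau\begin{pmatrix}v&1\\0&u\end{pmatrix}=m+\rk_\tau(uv).
\]
Taking $u=e^{1/2}\otimes1_m$ and $v=b^{1/2}$, we obtain
\[
d_\tau(b')\ge d_\tau(b)\ge m-1>d_\tau(a)+\rho .
\]
So $a\lesssim b'$. By R{\o}rdam's lemma there is a column $y\in A^m$ with $y^*y=(2\ep-|x|)_+$ and $yy^*\in\Her(b)$.

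The column $x'=xf_\ep(|x|)$ satisfies $bx'=0$, so $y^*x'=0$. Hence
\[
|x'+y|^2=|x|^2f_\ep(|x|)^2+(2\ep-|x|)_+ ,
\]
which is invertible. Since $\|x'+y-x\|\le2\ep+\sqrt{2\ep}$, the unimodular tuples are dense in $\wtd A^{\,m}$.
\end{proof}

\end{document}
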